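# Collapse of the self-attracting self-avoiding walk in three and more dimensions

Claude

*Autonomous unpublished manuscript*

*AMS classification:* 60K35, 82B41.
*Key words and phrases:* interacting self-avoiding walk, polymer collapse, surface free energy, patching, Peierls argument.

**Abstract.** A self-avoiding walk with $n$ vertices is rewarded for each pair of non-consecutive vertices that are neighbors. On the face-centered cubic lattice we prove that a large reward collapses the walk. Its diameter is of order $n^{1/3}$, and the logarithm of its partition function has a negative correction of order $n^{2/3}$. The same holds, with exponents $1/d$ and $(d-1)/d$, on spread-out lattices of every range in all dimensions $d\ge3$.

## 1. The model and the results.

Write $\|x\|=\max_i|x_i|$. We consider two kinds of lattice $\mathbf V$.

- The *face-centered cubic* (fcc) lattice: $d=3$, $L=1$, and $\mathbf V$ is the set of points of $\mathbb Z^3$ with even coordinate sum.
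- The *spread-out* lattices: $\mathbf V=\mathbb Z^d$, with any $d\ge3$ and any integer $L\ge1$.

In both cases, vertices $x,y$ are adjacent if $0<\|x-y\|\le L$. On the fcc lattice this is the nearest-neighbor relation. Let $\Delta$ be the degree.

A *walk* of length $n$ is a sequence of $n$ distinct vertices, each adjacent to the next. A *polygon* of length $n$ is a cycle with $n$ vertices. A *contact* of a walk $\gamma$ is a pair of adjacent vertices of $\gamma$ that are not consecutive. The *interacting self-avoiding walk* is the probability measure $\mathbf P_n$, on walks of length $n$ from the origin, that is proportional to $e^{\beta\,\mathrm{con}(\gamma)}$. Here $\mathrm{con}(\gamma)$ is the number of contacts. It is the standard lattice model of a polymer in a poor solvent, and goes back to Orr (1947).

For a finite graph $G$ with vertices in $\mathbf V$, a *boundary edge* is a lattice edge with exactly one vertex in $G$. Let $b(G)$ be the number of boundary edges. Since $\Delta n=2(n-1+\mathrm{con}(\gamma))+b(\gamma)$, we have

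$$\mathbf P_n(\gamma)=\frac{e^{-Jb(\gamma)}}{Z_n},\qquad Z_n=\sum_\gamma e^{-Jb(\gamma)},\qquad J=\beta/2. \tag{1.1}$$

Let $p_n$ be the same sum over polygons of length $n$, counted up to translation. Put

$$f=\limsup_{n\to\infty}n^{-1}\log p_n,\qquad \alpha=(d-1)/d.$$

It is an old prediction that for large $\beta$ the walk forms a globule of diameter of order $n^{1/d}$ (see de Gennes (1979); den Hollander (2009)). Owczarek, Prellberg and Brak (1993) predicted in addition that the surface of the globule contributes a term of order $-n^\alpha$ to $\log Z_n$. We prove both predictions for strong attraction.

**Theorem 1.** *There is $J_0=J_0(\mathbf V)$ such that for each $J\ge J_0$ there are $C_1,C_2>0$ with*

$$\exp(fn-C_1n^\alpha)\le p_n\le Z_n\le\exp(fn-C_2n^\alpha)$$

*for all large $n$.*

**Theorem 2.** *For each $J\ge J_0$ there are $C_1,C_2>0$ such that, for all $n$ and all $t\ge C_1n^{1/d}$,*

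$$\mathbf P_n[\operatorname{diam}\gamma\ge t]\le\exp(-C_2t).$$

**Remark 1.** Every walk of length $n\ge2$ has diameter and radius of gyration at least $cn^{1/d}$. So both are of exact order $n^{1/d}$, and the size exponent in three dimensions is $\nu=1/3$. Theorem 1 also shows that the free energy of walks exists for $J\ge J_0$ and equals that of polygons.

**Remark 2.** If $d\ge5$ and $L$ is large, the walk is diffusive at $\beta=0$ (Madras and Slade (1993), Chapter 6). On these lattices the exponent therefore takes both values $1/2$ and $1/d$.

**Remark 3.** The nearest-neighbor simple cubic lattice is not covered. It is bipartite, and a parity obstruction makes Lemma 4 false there. Nor do we obtain any information near the conjectured theta point.

Earlier rigorous work falls into three groups.

- For the undirected model, Tesi et al. (1996) proved that the free energy of polygons exists. Ueltschi (2002) and Hammond and Helmuth (2019) proved mean-field behavior for related models with weak attraction and $d\ge5$.
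- Collapse has been proved for restricted families of planar paths. See Carmona, Nguyen and Pétrélis (2016) and Legrand and Pétrélis (2021) for partially directed walks, and Pétrélis and Torri (2018) for prudent walks. The last paper lists collapse of the unrestricted walk as an open problem.
- Berestycki and Yadin (2019) studied a boundary penalty like (1.1) for random walks without self-avoidance.

We know of no earlier proof of either theorem on any lattice of dimension at least three.

The difficulty is that a dense walk still has entropy of order $n$. Comparing energy with entropy gives $b(\gamma)\le Cn/J$, but a long necklace of small beads also satisfies this bound. One must compare partition functions up to errors of surface order, without knowing $f$.

We use the method developed by Zhang (2007) for minimum cutsets. Zhang replaces a tangled boundary by a connected set of large cubes, to which a Peierls argument applies. He then cuts where the trace is small, fixes the trace, and patches independent copies into one large cutset. We follow the same plan. We fix the set of blocks bounding a walk, and patch independent walks with this boundary until they fill space. Their boundary energy disappears, but the patched system cannot have free energy above $f$. Hence large boundaries are rare.

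Zhang's pieces are boxes, matched by reflection. Our pieces do not tile, so we let them overlap, as in the dead leaves model of Matheron (1968). The entropy of the visible parts is bounded by the chain-rule proof of Shearer's inequality (see Chung et al. (1986)). A bound on the surface still allows tentacles of length $n^\alpha$. Section 7 removes them by a truncation similar to that used for isoperimetric clusters (see Maggi (2012)).

Throughout, $J\ge1$. In Sections 2–5, positive constants $C,c$ depend only on the lattice, and subscripts show any further dependence. Their values may change from line to line.

## 2. A construction for joining paths.

A *system* is a finite graph with vertices in $\mathbf V$ and all degrees at most two. Other vertices of $\mathbf V$ are *vacant*. During a construction we allow *virtual* edges, which may connect any two vertices. A vertex of degree $j$ carries $2-j$ *ends*. The two ends of a path are *partners*. Joining two ends that are not partners, through vacant vertices, closes no cycle.

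We use the following fact repeatedly for systems without virtual edges.

> **(2.1)** Changing a system inside a given set of $q$ vertices changes its number of vertices and of boundary edges by at most $Cq$. At most $e^{Cq}$ systems lead to the same result.

Let $S_k$ be the sphere of radius $k$ about the origin in the graph distance. On a spread-out lattice it is the shell $(k-1)L<\|x\|\le kL$. On the fcc lattice it consists of the vertices on the boundary of $kP$, where $P$ is the cuboctahedron spanned by the twelve steps. In both cases $S_k$ is connected.

**Lemma 1.** *Let $k\ge8$ and $E\subset S_{k+1}$. Suppose each vertex of $E$ has at most one neighbor in $E$. Then the vertices of $E$ can be matched to distinct neighbors in $S_k$.*

**Proof.** On a spread-out lattice, send each $v\in E$ to the nearest point of $[-kL,kL]^d$. If $v,v'$ have the same image, they are adjacent, and we may assume $kL\le|v_i|<|v_i'|$ for some $i$. In that case move the $i$th coordinate of the image of $v$ one unit toward zero. The new image is in $S_k$ and is adjacent to $v$.

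Now, whenever $v$ has image $z$, each $v_i-z_i$ is zero or has the sign of $z_i$. So two vertices with the same image are adjacent. But the only neighbor of a redirected $v$ in $E$ is $v'$, whose image is different. Thus the map is injective.

On the fcc lattice, we map the relative interior of each face of $(k+1)P$ into that of the corresponding face of $kP$. First take a corner, edge or triangle, spanned by steps $s_i$. Its interior vertices are the sums $\sum a_is_i$ with positive integers $a_i$ of total $k+1$. Split the points of $E$ in this face into singletons and adjacent pairs. From all points of a group subtract the same $s_i$, chosen so that $a_i\ge3$ for one of them. Points with the same image would differ by some $s_i-s_j$, and so would be in the same group. Hence the images are distinct.

For a square face, identify the two interiors with the square grids $[1,k]^2$ and $[1,k-1]^2$. The point $(i,j)$ is then adjacent to $(i-a,j-b)$ for $a,b\in\{0,1\}$. Among any three consecutive points of a row or column there is a gap, that is, a point not in $E$. Choose a gap in each row and move all later points of the row back by one. In rows $1,2,3$ choose the gap among the first three positions, and in rows $4,5,6$ among the last three. Each new column then agrees with an old column in three consecutive rows, so it has a gap. Close one gap in each column in the same way. $\Box$

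For a constant $\ell$ fixed in the next proof, let $\Gamma^+$ be the set of vertices within graph distance $\ell+1$ of $\Gamma$.

**Lemma 2.** *Let $\Gamma\subset\mathbf V$ be finite, nonempty and connected. Let $G$ be a system whose components all meet $\Gamma$. Suppose that no virtual edge touches $\Gamma^+$ and that at most two ends lie outside $\Gamma^+$. Then changes inside $\Gamma^+$, using only lattice edges, turn $G$ into a single path. If no end lies outside $\Gamma^+$, one can also obtain a single cycle.*

**Proof.** If two ends lie outside $\Gamma^+$, connect them by a temporary virtual edge. So we may assume that at most one does.

To *clean* at $x\in\Gamma$, delete all vertices within distance $\ell$ of $x$, and then all isolated vertices on $x+S_{\ell+1}$. For $k=\ell,\ell-1,\dots$, do the following.

1. While two ends on $x+S_{k+1}$ are adjacent and are not partners, join them by an edge.
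2. By Lemma 1, extend the remaining ends on this sphere to distinct vertices of the vacant sphere $x+S_k$. Let $q$ be their number. Stop if $q\le2$.
3. Take a rooted spanning tree of $x+S_k$. Repeatedly detach a minimal full subtree containing at least three ends. It contains at most $2\Delta+1$ ends, so we get at least $(q-2)/(2\Delta+1)$ disjoint subtrees. In each one, some end is linked to two others by tree paths with no end in their interiors. One of these two is not its partner, and we join that pair. The subtrees are treated in turn.

Each round multiplies $q-2$ by at most $1-2/(2\Delta+1)$. Initially $q\le C\ell^d$, so there are at most $C\log\ell$ rounds. Fix $\ell$ so large that we always stop with $k\ge8$.

A cleaning closes no cycle. It leaves at most two ends within distance $\ell+1$ of $x$. These lie within distance $\ell$ of $x$, on a sphere that is otherwise vacant.

Now follow a path, with repetitions allowed, through all of $\Gamma$, and clean at each vertex. The ends left by one cleaning are treated by the next. Afterwards there is no cycle, and there are at most three ends. The number of ends is even, so the system is a single path or is empty. If it is empty, insert a triangle. If the path has both ends in $\Gamma^+$, join them along the last sphere to get a cycle. To get a path from a cycle, remove the temporary edge if there is one, and otherwise an edge in $\Gamma^+$. $\Box$

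The next lemma is a form of Hammersley's concatenation argument.

**Lemma 3.** *There is a constant $j_0$ such that*

$$p_{n+1}\ge e^{-CJ}p_n,\qquad e^{-CJ}Z_n\le Z_{n+1}\le e^{CJ}Z_n, \tag{2.2}$$

$$p_np_m\le e^{CJ}(n+m)^dp_{n+m+j_0},\qquad Z_np_m\le e^{CJ}(n+m)^dZ_{n+m+j_0}, \tag{2.3}$$

$$p_n\le e^{CJ}n^de^{fn}. \tag{2.4}$$

**Proof.** Order $\mathbf V$ lexicographically. Every negative step $s$, except the smallest, is adjacent to a positive step $s'$. On a spread-out lattice take the unit vector $s'=e_i$, where $s_i>-L$. On the fcc lattice one of $(0,1,\pm1)$, $(1,-1,0)$ works.

Let $v$ be the largest vertex of a polygon. One of its edges goes from $v$ to $v+s$ with such an $s$, and we insert $v+s'$ into this edge. This map is injective, because $v+s'$ is the new largest vertex. For a walk do the same, or append the largest step if $v$ is an endpoint. Deleting the last vertex of a walk gives the remaining bound in (2.2).

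For (2.3), place the second object so that its smallest vertex is one positive step beyond the largest vertex of the first. Apply Lemma 2 with $\Gamma$ consisting of these two vertices. The length changes by at most a constant $j_0$, and (2.2) corrects it. Given the result, $\Gamma$ has at most $C(n+m)^d$ positions. Now use (2.1).

Finally, put $q_n=p_n/(e^{C'J}(n+j_0)^d)$ with $C'$ large. By (2.3), $q_{2n+j_0}\ge q_n^2$. Iterating gives $\log q_n\le f(n+j_0)$. Since $f\le\log\Delta$, (2.4) follows. $\Box$

## 3. Filling blocks.

Let $w$ be a large even integer, and let $a\in\{0,\dots,w-1\}^d$ be an *offset*. The *blocks* are

$$B_u=\mathbf V\cap(a+wu+[0,w)^d),\qquad u\in\mathbb Z^d.$$

The indices $u$ are called *sites*. Two sites are adjacent if $\|u-u'\|=1$. Write $B(U)=\bigcup_{u\in U}B_u$. From now on, distances refer to $\|\cdot\|$, except in the notation $\Gamma^+$.

The next lemma absorbs any number of ends into a set of blocks. Its error is of smaller order than the area of the faces.

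**Lemma 4.** *Let $U$ be a finite nonempty connected set of sites, and let $N(U)$ be the set of vertices within distance $2w/5$ of $B(U)$. Let $G$ be a system of paths with no vertex in $B(U)$ and no virtual edge touching $N(U)$. Suppose all ends are within distance $L$ of $B(U)$, except possibly for one adjacent pair within distance $w/3+L$.*

*Then changes inside $N(U)$ turn $G$ into a single cycle whose vertex set differs from that of $G\cup B(U)$ in at most $Cw^{d-2}|U|$ vertices. If there is no exceptional pair, all changes are within distance $C$ of $B(U)$.*

**Proof.** Select two coordinates. On a spread-out lattice, a *sheet* is obtained by fixing the other coordinates. On the fcc lattice, it is obtained by restricting the third coordinate to two consecutive values. In both cases a sheet has one vertex for each pair $(i,j)$ of selected coordinates, and

$$(i,j)\text{ and }(i',j')\text{ are adjacent if }\max(|i-i'|,|j-j'|)=1. \tag{3.1}$$

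In each block of $U$, measure coordinates from its lowest corner. The *core* consists of the vertices with all coordinates in $[4,w-4)$. The vertices with exactly one coordinate outside this range form $2d$ *plates*. Slice the core into sheets, and cover each slice by a path from a corner to a corner. Slice each plate into strips $[1,w-8]\times[1,4]$, with row $1$ on the face of the block. We cover each strip as follows.

For each $i$, consider the vertices of the sheet in columns $2i-1,2i$ and rows $1-L,\dots,0$. They form a clique, and all are adjacent to both $(2i-1,1)$ and $(2i,1)$. Join non-partner ends in this clique until at most two ends remain.

- If two remain, extend one to each of $(2i-1,1)$ and $(2i,1)$.
- If one remains, extend it through both vertices.
- If none remains, connect these two vertices by an edge.

Row $1$ is now covered, with at most one end at each vertex.

Next insert the edge from $(1,2)$ to $(1,3)$, and move to the right in rows $2$ and $3$, always carrying one or two ends. At column $i\ge2$ there are three cases.

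- If $(i,1)$ has no end, extend the carried ends so as to cover $(i,2)$ and $(i,3)$.
- If it has an end and we carry one, extend the former to $(i,2)$ and the latter to $(i,3)$.
- If it has an end and we carry two, join it through $(i,2)$ to a carried end that is not its partner. Extend the other to $(i,3)$.

Finally cover row $4$ by a path. No cycle has been closed.

Let $\Gamma$ consist of the vertices within distance $L+5$ of the $(d-2)$-dimensional faces of the blocks of $U$. Since $d\ge3$, this set is connected, and $|\Gamma|\le Cw^{d-2}|U|$. It contains all uncovered vertices of $B(U)$, and all remaining ends except the exceptional pair. We reach that pair by adding to $\Gamma$ a shortest path, with at most $Cw\le Cw^{d-2}$ vertices. Lemma 2 finishes the proof. $\Box$

Apply Lemma 4 to a single block and the empty system. We get a polygon of length at least $cw^d$ with at most $Cw^{d-1}$ boundary edges. Letting $w\to\infty$ shows that

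$$0\le f\le\log\Delta. \tag{3.2}$$

We also need a standard topological fact (see Timár (2013)).

**Lemma 5.** *Color the sites in two colors, and consider the connected components of each color. Their adjacency graph is a tree. If $K$ and $F$ are adjacent components, the sites of $K$ adjacent to $F$ form a connected set.*

**Proof.** Take one component of the set of sites of $K$ adjacent to $F$, and let $\mathcal E$ be the set of edges from it to $F$. Every triangle of sites contains an even number of edges of $\mathcal E$. Every closed path is a sum of triangles modulo two, so it has the same property. If either assertion failed, some closed path would contain exactly one edge of such a set $\mathcal E$. $\Box$

## 4. Patching walks.

The *pattern* $\gamma_u$ of a walk at a site $u$ is its restriction to the vertices within distance $L$ of $B_u$. It determines three numbers:

- $n_u$, the number of vertices of $\gamma$ in $B_u$;
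- $b_u$, the number of boundary edges whose occupied vertex is in $B_u$;
- $v_u$, the number of vacant vertices of $B_u$ within distance $L$ of its complement.

Put $e_u=fn_u+Jb_u$.

Fix a finite set $\Phi$ of *free* sites. Its components are *zones*, and the components of its complement are *cells*. A *patchwork* is a family of patterns, indexed by the sites outside $\Phi$, with two properties.

- The patterns in the unbounded cell are empty.
- The patterns in each bounded cell $F$ come from a single walk $\gamma^F$. The sites of the blocks containing its endpoints can be joined to infinity without meeting $F$.

Let $\sum^*$ denote a sum over the sites outside $\Phi$ that are adjacent to $\Phi$.

**Lemma 6.** *For every $\Phi$,*

$$\sum_{\text{patchworks}}\exp\Big(-\sum_{u\notin\Phi}e_u-J\Delta{\sum_u}^{*}v_u\Big)\le\exp\big(C(Jw^{d-2}+w^d)|\Phi|\big).$$

**Proof.** We turn each patchwork into a family of polygons. Let $G$ be the union, over bounded cells $F$, of the restrictions of $\gamma^F$ to $B(F)$. It is a system of paths, and each end lies within distance $L$ of the blocks of exactly one zone.

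By Lemma 5, the cells and zones form a tree, which we root at the unbounded cell. The walk $\gamma^F$ begins and ends on the root side of $F$. Whenever it leaves $F$ for a child zone, it next enters $F$ from that same zone. This has two consequences.

1. Each cell has an even number of ends at each adjacent zone.
2. Form a multigraph $G^*$ whose nodes are the zones and whose edges are the paths of $G$. All paths in a cell belong to the same component of $G^*$ as the parent zone of that cell.

Suppose the parent cell of a zone $U$ has no end at $U$, but has an occupied vertex within distance $w/3$ of $B(U)$. Then delete an edge at that vertex, and assign the two new ends to $U$. Properties 1 and 2 remain true.

All degrees in $G^*$ are even. Choose an Euler circuit in each component, and represent its passages through zones by virtual edges. Now treat the zones in turn. At $U$, remove its virtual edges and apply Lemma 4 to the resulting paths. In the end, each component of $G^*$ has become one polygon.

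We check that these polygons are disjoint and non-adjacent. Different cells are non-adjacent, and so are the sets $N(U)$. The paths in the children of $U$ belong to the component of $U$. The same is true for its parent, unless that cell has no occupied vertex within distance $w/3$ of $B(U)$. In that case the changes at $U$ stay within distance $C$ of $B(U)$. This proves the claim.

By property 2, each component of $G^*$ has a highest zone $U$ in the tree, and everything else in that component is separated from infinity by $U$. Its polygon therefore lies in a box determined by $U$, with $A\le(Cw|U|)^d$ vertices.

Give the final system $G'$ the weight $\exp(-f|G'|-Jb(G'))$. This weight factorizes over the polygons. By (2.4), the total weight of all possible results is at most

$$\prod_U\Big(1+A\sum_{m\le A}p_me^{-fm}\Big)\le\exp\big(C(J+w)|\Phi|\big).$$

By Lemma 4,

$$|G'|\le\sum n_u+Cw^d|\Phi|,\qquad b(G')\le\sum b_u+\Delta{\sum}^*v_u+Cw^{d-2}|\Phi|.$$

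Finally, $G'$ determines the patterns at all sites not adjacent to $\Phi$. So it arises from at most $\exp(Cw^d|\Phi|)$ patchworks. These bounds and (3.2) prove the lemma. $\Box$

Now fix a finite nonempty set $W$ of sites. Let $W'$ be the set of sites outside $W$ that are adjacent to it. Consider the following conditions on a walk, where $C_0=3^d\cdot2dL$.

- **(A)** The sites of the blocks containing its endpoints can be joined to infinity without meeting $W$.
- **(B)** The sum of $v_u$ over the sites $u\in W$ adjacent to $W'$ is at most $C_0w^{d-2}|W'|$.
- **(C)** $\sum_{u\in W}v_u\le|W|$.

Let $\Xi$ be the sum of $\exp(-\sum_{u\in W}e_u)$ over the distinct families $(\gamma_u)_{u\in W}$ that come from walks satisfying (A)–(C). The main point of the next bound is that it has no term proportional to $|W|$.

**Lemma 7.** *For every $W$ and every offset,*

$$\log\Xi\le C(Jw^{d-2}+w^d)|W'|.$$

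**Proof.** Assume $\Xi>0$, and normalize its terms to a probability measure $\mu$. Order $W$. With $H$ denoting Shannon entropy under $\mu$, put

$$h_u=H(\gamma_u\mid\gamma_{u'},\,u'<u)-\mathbf E_\mu e_u.$$

By the chain rule,

$$\sum_{u\in W}h_u=\log\Xi. \tag{4.1}$$

Let $\bar W=W\cup W'$, and fix a large $M$. Let $x_1,x_2,\dots$ be independent and uniform in a finite set of sites containing $[-M,M]^d-\bar W$. The $j$th *leaf* is an independent sample from $\mu$, translated by $wx_j$. It *covers* the sites in $\bar W+x_j$.

For $\|u\|<M$, let $j$ be the first leaf covering $u$. If $u-x_j\in W$, give $u$ the pattern of that leaf. Otherwise declare $u$ free. Sites with $\|u\|=M$ are free, and sites beyond them get the empty pattern.

If $u$ takes its pattern from leaf $j$, that leaf covers all neighbors of $u$. Hence adjacent non-free sites in the window use the same leaf. By (A), we have built a patchwork.

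Condition on the sequence $(x_j)$, which determines $\Phi$. The leaves are independent, and conditioning reduces entropy. So the entropy of the patchwork minus the mean of $\sum e_u$ is at least $\sum h_{u-x_j}$, summed over the non-free sites of the window. Jensen's inequality and Lemma 6 give

$$\sum_uh_{u-x_j}\le J\Delta\,\mathbf E\Big[{\sum}^*v_u\,\Big|\,(x_j)\Big]+C(Jw^{d-2}+w^d)|\Phi|. \tag{4.2}$$

We average over $(x_j)$. The position $u-x_j$ of a site in its first leaf is uniform in $\bar W$. By (4.1), the left side has mean $\log\Xi/|\bar W|$ per site. Each site of the window is free with probability $|W'|/|\bar W|$.

It remains to bound $\sum^*v_u$. Let $u$ be non-free, with a free neighbor $u'$. There are two cases away from the edge of the window.

- Both sites have the same first leaf. By (B), this contributes at most $C_0w^{d-2}|W'|/|\bar W|$ per site.
- The first leaf covering either site makes $u'$ free and misses $u$. This has probability at most $|W'|/|\bar W|$. Given this event, the position of $u$ in its own first leaf is still uniform. By (C), its mean contribution is at most one.

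The edge of the window contributes $O(M^{d-1})$. Divide (4.2) by the number of sites in the window and let $M\to\infty$. $\Box$

## 5. Estimates for the surface of a walk.

Let $\bar B_u=\mathbf V\cap(wu+[0,2w)^d)$. This set contains $B_u$ for every offset. Call $u$ *visited* if $\gamma$ meets $\bar B_u$. The visited sites form a connected set of size between $nw^{-d}$ and $2^dn$.

For a finite set $\mathcal S$ of sites, take the union of $\mathcal S$ and the unvisited sites. Let $T(\gamma,\mathcal S)$ be the number of visited sites that lie in, or are adjacent to, its unbounded component. Thus $T(\gamma)=T(\gamma,\emptyset)$ is the size of the outer surface of the walk. Nonempty sets $\mathcal S$ will be needed in Section 7.

**Lemma 8.** *There are $w$ and $J_0$, and integers $y(\gamma,\mathcal S)\ge T(\gamma,\mathcal S)$, with the following properties.*

*(a) For every integer $\lambda\ge1$, the visited sites meet at most $Cn\lambda^{-d}+y(\gamma,\mathcal S)$ of the cubes $\lambda z+[0,\lambda)^d$, $z\in\mathbb Z^d$.*

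*(b) For $J\ge J_0$ there is $D=D(J)$ such that, for any choice of sets $\mathcal S_\gamma$,*

$$\sum_\gamma\exp\big(-Jb(\gamma)+y(\gamma,\mathcal S_\gamma)-D|\mathcal S_\gamma|\big)\le\exp(fn+Dn^{1/d}). \tag{5.1}$$

*The sum is over walks of length $n$ from any fixed vertex.*

**Proof.** Put $\eta=w^{-2d-1}$.

*Step 1: the set $W$.* Call $u$ *poor* if $\bar B_u$ has more than $w^{d-1}$ vacant vertices, and *rich* otherwise. If $u$ is adjacent to a rich site, the overlap of their enlarged blocks contains at least $w^{d-1}$ occupied vertices. In particular, $u$ is visited.

The edge-isoperimetric inequality in a box says that, if a set and its complement both have at least $m$ vertices, then at least $cm^\alpha$ edges connect them (see Bollobás and Leader (1991)). It transfers to the fcc lattice through $x\mapsto(x_1,\lfloor x_2/2\rfloor,x_3)$, under which grid edges correspond to paths of at most two steps. Hence:

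> **(5.2)** If $u$ is poor and visited, then $\bar B_u$ contains a boundary edge. If $u$ is poor and adjacent to a rich site, then $\bar B_u$ contains at least $cw^{d-2+1/d}$ boundary edges.

For each endpoint $x$ of $\gamma$, choose a path of sites from $\lfloor x/w\rfloor$ to infinity containing at most $Cn^{1/d}$ rich sites. Such a path exists because at least $n^\alpha$ parallel coordinate lines pass within distance $n^{1/d}$ of $\lfloor x/w\rfloor$. The sites of these two paths and of $\mathcal S$ are *seeds*. The number $\sigma$ of rich seeds satisfies

$$\sigma\le|\mathcal S|+Cn^{1/d}. \tag{5.3}$$

A site is *bad* if it is within distance one of a poor site or a seed. A *cluster* is a component of bad sites. A bad site with a non-bad neighbor is rich, and so is visited. By Lemma 5, a path of visited sites that leaves a cluster and returns can be rerouted along its boundary. So the visited sites of each cluster form a nonempty connected set.

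List the bounded clusters so that their numbers of visited sites are $y_1\ge y_2\ge\cdots$. There are at most $2^dn$ of them. Let $N$ be the largest index with

$$y_N\ge\eta(n/N)^{1/2}, \tag{5.4}$$

or zero if there is none. Let $X$ be the union of the unbounded cluster and the first $N$ bounded ones. Let $W$ be the complement of $X$, let $Y$ be the set of visited sites in $X$, and put $y=|Y|$. Then $W'\subset Y$ and $y\ge T(\gamma,\mathcal S)$.

By isoperimetry, the $i$th bounded cluster has at most $Cy_i^{3/2}$ sites. So the number of bad sites in $W$ is at most

$$C\sum_{i\le2^dn}\eta^{3/2}(n/i)^{3/4}\le C\eta n. \tag{5.5}$$

In particular, $|W|\le Cn$. A cube containing a visited site either lies in $W$ or meets $Y$. This proves (a).

*Step 2: the energy outside $W$.* Each site of $Y$ is within distance one of a rich seed or of a poor visited site in $X$. Each site of $W'$ is within distance one of a rich seed or of a poor site in $X$ that has a rich neighbor. Poor sites in $X$ are at distance at least two from $W$. So their enlarged blocks miss $B(W)$ for every offset.

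Put $g=b(\gamma)-\sum_{u\in W}b_u$. By (5.2),

$$y\le C(g+\sigma),\qquad |W'|\le Cw^{-(d-2+1/d)}g+C\sigma. \tag{5.6}$$

Consequently,

$$g+C_w\sigma\ge cw^{d-2+1/d}|W'|+cy. \tag{5.7}$$

*Step 3: conditions (A)–(C).* The two paths of seeds and their neighbors lie in $X$. This gives (A) for every offset.

The sites of $W$ adjacent to $W'$ are rich, and there are at most $3^d|W'|$ of them. A vacant vertex of $\bar B_u$ is counted in $v_u$ for at most a fraction $2dL/w$ of the offsets. So (B) holds for some offset $a$, which we select.

Call $\gamma$ *regular* if $b(\gamma)+\sigma\le\eta n$. For such a walk, (5.6) gives $|W|\ge nw^{-d}-y\ge nw^{-d}/2$. If $u\in W$ and $v_u>0$, then either $u$ is bad or $\bar B_u$ contains a boundary edge. By (5.5), $\sum_{u\in W}v_u\le Cw^d\eta n$. So (C) holds for regular walks when $w$ is large.

*Step 4: counting.* Choose a visited site in each of the $N$ selected bounded clusters, and list these sites in the order in which the walk visits them. Starting from the first site of the walk, their successive differences have total $\ell^1$ length at most $Cn$. So there are at most $(Cn/N)^{dN}$ possible lists. By (5.4) and $Ny_N\le y$, this is at most $e^{C_wy}$.

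Each component of $Y$ contains a listed site or the first site of the walk. The usual bound on connected sets then leaves $e^{Cy}$ choices for $Y$. The set $W$ is determined by saying which neighbors of $Y$ belong to it. Thus, for given $y$, there are at most $e^{C_wy}$ triples $(Y,W,a)$.

Given the triple and the patterns on $W$, there are at most $e^{C_wy}$ walks, since all other vertices of the walk lie in $B(Y)$. Also, by (3.2),

$$fn+Jb(\gamma)\ge\sum_{u\in W}e_u+Jg.$$

Fix $w$ so large that the coefficient $cw^{d-2+1/d}$ in (5.7) exceeds the coefficient $Cw^{d-2}$ of $J$ in Lemma 7. That lemma, (5.7) and $|W'|\le y$ now give

$$\sum_{\gamma\text{ regular}}\exp\big(-fn-Jb(\gamma)+y-C_wJ\sigma\big)\le\sum_{y\ge1}\exp\big((C_w'-cJ)y\big)\le1$$

for all large $J$.

For any other walk, (5.6) shows that the exponent on the left is at most $-(J-C)\eta n$. There are at most $\Delta^n$ walks, so these also contribute at most one for large $J$. With (5.3), this proves (b). $\Box$

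## 6. Proof of Theorem 1.

From now on, $w$ and $J\ge J_0$ are fixed, the offset is zero, and constants may depend on $J$.

By isoperimetry, $T(\gamma)\ge cn^\alpha$ for every walk. Since $1/d<\alpha$, (5.1) gives the upper bound on $Z_n$. Deleting an edge of a polygon shows that $p_n\le Z_n$.

For the lower bound, we first find one good length at each scale. Fix a large integer $\lambda$, and let $N\to\infty$ along a sequence with $p_N=e^{fN+o(N)}$. By (5.1), the walks of length $N$ with $y(\gamma,\emptyset)\le N\lambda^{-d}$ eventually carry at least half of $Z_N$.

Partition $\mathbf V$ into cubes of side $w\lambda$. By Lemma 8(a), these walks meet at most $C_3N\lambda^{-d}$ cubes. Call a cube *loaded* if it contains at least $\lambda^d/(2C_3)$ vertices of the walk. Loaded cubes contain at least half of the walk, so there are at least $cN\lambda^{-d}$ of them. Put

$$\kappa=\max\{p_ie^{-fi}:\ \lambda^d/(4C_3)\le i\le2(w\lambda)^d\}.$$

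Let $G$ be the restriction of the walk to a cube containing neither endpoint. Apply Lemma 2, with $\Gamma$ the set of vertices within distance $2L$ of the boundary of the cube. This turns $G$ into a polygon. By (2.1) and (2.4), the sum of $e^{-f|G|-Jb(G)}$ over all possible $G$ is at most $e^{C\lambda^{d-1}}$. For loaded cubes it is at most $\kappa e^{C\lambda^{d-1}}$.

The cubes that are met form a connected set. Choosing this set, the loaded cubes and the edges between cubes costs at most $e^{C\lambda^{d-1}}$ per cube. So does the error in the number of boundary edges. The cubes containing the endpoints contribute a factor at most $C_\lambda$. Therefore

$$e^{o(N)}\le\tfrac12Z_Ne^{-fN}\le C_\lambda\,e^{CN/\lambda}\min(\kappa,1)^{cN\lambda^{-d}-2}.$$

Letting $N\to\infty$ gives

$$\kappa\ge\exp(-C\lambda^{d-1}). \tag{6.1}$$

Put $a_n=fn-\log p_n$. For large $n$, choose $\lambda$ with $n/4\le2(w\lambda)^d\le n/2$. By (6.1), there is $i\in[cn,n/2]$ with $a_i\le Cn^\alpha$. By (2.3),

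$$a_n\le Cn^\alpha+a_{n-i-j_0}.$$

On iterating, the lengths decrease geometrically. Hence $a_n\le Cn^\alpha$, and Theorem 1 is proved. $\Box$

We record two consequences. By (5.1), there is $C_4$ such that

$$\mathbf P_n[T(\gamma)\ge s]\le e^{-s/2}\qquad\text{for }s\ge C_4n^\alpha. \tag{6.2}$$

By (2.2), (2.3) and the lower bound for polygons, for $n\ge2$ and $m\ge1$,

$$Z_me^{f(n-m)}\le Z_n\exp\big(C(n-m)_+^\alpha+C(m-n)_++C\log n\big). \tag{6.3}$$

## 7. Proof of Theorem 2.

We show that a walk of large diameter has a part with a large surface and a small volume, which can be cut off cheaply.

Put $r=n^{1/d}$, where we may assume $n\ge2$. Let $O$ be the unbounded component of unvisited sites, let $\Lambda$ be its complement, and let $\Sigma$ be the set of sites of $\Lambda$ adjacent to $O$. Then $|\Sigma|=T(\gamma)$, and $\Sigma$ is connected by Lemma 5.

Suppose $\operatorname{diam}\gamma\ge t\ge C_1r$, with $C_1$ large. Then $|\Sigma|\ge\operatorname{diam}\Sigma\ge ct$. By (6.2), it is enough to consider walks with $|\Sigma|\le C_4r^{d-1}$. We shall choose a small $\epsilon$, then a large $A$, and finally $C_1$. Constants without subscripts do not depend on these choices.

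*Step 1: covering the bulk.* At stage $k\ge0$ we have cubes of sites $Q_0,\dots,Q_{k-1}$. Let $E_k$ be the unbounded component of the complement of their union. Put

$$T_k=|\Sigma\cap E_k|,\qquad r_k=T_k^{1/(d-1)}.$$

Stop if $T_k\le Ar$. Otherwise add a cube $Q_k$ of radius $r_k$ that contains as many sites of $\Sigma\cap E_k$ as possible. Then increase the radius of each $Q_i$, $i\le k$, by

$$h_{i,k}=r_k+r_i(Ar/T_k)^{1/(d-2)}. \tag{7.1}$$

Stop if now $T_{k+1}>(1-\epsilon)T_k$. Otherwise continue.

Until we stop, $T_k$ decreases geometrically and exceeds $Ar$. Both terms of (7.1) are therefore geometrically summable in $k$. So there are at most $C_\epsilon\log n$ cubes, and

$$\operatorname{radius}(Q_i)\le C_\epsilon r_i,\qquad r_i\le C(1-\epsilon)^{i/(d-1)}r. \tag{7.2}$$

The projection of $\Sigma$ on an axis is an interval. It is covered by the projections of the cubes and by $T_k$ further points. Hence $ct\le C_\epsilon r+T_k$. For large $C_1$, this rules out the first way of stopping. We thus stop in the second way, at a stage $k$ where

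$$\tau:=T_k\ge\max(Ar,\,ct/2). \tag{7.3}$$

*Step 2: the remaining volume is small.* For $\theta\in[1/2,1]$, perform the last enlargement with $\theta h_{i,k}$ in place of $h_{i,k}$. Let $E(\theta)$ be the resulting unbounded component. Then

$$|\Sigma\cap E(\theta)|\ge(1-\epsilon)\tau. \tag{7.4}$$

By the choice of $Q_k$, no cube of radius $r_k$ contains more than $\epsilon\tau$ sites of $\Sigma\cap E_k$. A cube $Q$ of radius $r_k/4$ centered in $E(1/2)$ lies in $E_k$. Isoperimetry in $Q$ gives, for small $\epsilon$,

$$\min(|Q\cap\Lambda|,|Q\setminus\Lambda|)\le C|Q\cap\Sigma|^{d/(d-1)}\le|Q|/4.$$

Move the center to infinity within $E(1/2)$. The fraction of $Q$ lying in $\Lambda$ changes by $O(1/r_k)$ at each step, and is eventually zero. So the minimum is always the first term. Covering $E(1/2)$ by such cubes with bounded overlap, we obtain

$$m:=|\Lambda\cap E(1/2)|\le C(\epsilon\tau)^{1/(d-1)}\tau. \tag{7.5}$$

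*Step 3: a cheap cut.* Put $q=\epsilon^{1/(d-1)}\tau$. Let $I(\theta)$ be the set of sites of $\Lambda\cap E(\theta)$ adjacent to a cube. Let $P_i(\theta)$ be the number of sites of $\Sigma\cap E(\theta)$ adjacent to $Q_i$.

A given site stays in $I(\theta)$ for a range of $\theta$ of length at most $1/r_k$. It is counted in $P_i(\theta)$ for a range of length at most $1/h_{i,k}$. So, for uniform $\theta$, the mean of $|I|$ is at most $2m/r_k\le Cq$. By Jensen's inequality, (7.1) and (7.2), the mean of $\sum_ir_iP_i^{(d-2)/(d-1)}$ is at most

$$C\tau\sum_i\Big(\frac{r_i}{Ar}\Big)^{1/(d-1)}\le C_\epsilon A^{-1/(d-1)}\tau.$$

Fix $\theta$ for which both quantities are at most three times these bounds, and write $E=E(\theta)$.

Any $P$ sites on the boundary of a cube of radius $\rho\ge1$ lie, together with its center, in a connected set of at most $C\rho(1+P^{(d-2)/(d-1)})$ sites. To see this for $P\ge1$, take a net of mesh $\rho P^{-1/(d-1)}$ on the boundary. Link neighboring net points, link each given site to the net, and link the net to the center.

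Let $K$ be a component of the complement of $E$, and let $K'$ be the set of sites of $E$ adjacent to $K$. By Lemma 5, $K'$ is connected. So each component of $\Lambda\cap K'=I\cap K'$ contains a site of $\Sigma$, unless it is all of $K'$. By the same lemma, the cubes in $K$ that are adjacent to $E$ have a connected union.

Apply the preceding construction to each of these cubes, and link their centers along a spanning tree of adjacent or overlapping cubes. Adding $I\cap K'$, with one more link if $I\cap K'=K'$, gives a connected set of sites. Let $\Gamma_K$ be the union of the blocks within one site of this set. For large $A$,

$$\sum_K\big(|\Gamma_K|+\operatorname{diam}(B(K)\cup\Gamma_K)\big)\le C|I|+C_\epsilon\sum_ir_i\big(1+P_i^{(d-2)/(d-1)}\big)\le Cq. \tag{7.6}$$

Every edge of $\gamma$ leaving $B(K)$ has both vertices in $\Gamma_K$.

*Step 4: two new walks.* By (7.4) and $|I|\le Cq$, the walk visits $B(E)$ when $\epsilon$ is small.

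For the outer walk, delete the parts of $\gamma$ before its first and after its last visit to $B(E)$. Replace each remaining excursion into a set $B(K)$ by a virtual edge, whose vertices are in $\Gamma_K$. This gives one path. Now consider in turn the components of $\bigcup_K\Gamma_K^+$ that contain virtual edges. Remove the virtual edges in that component and apply Lemma 2 to it. The virtual edges in other components are out of reach. We end with a walk $\gamma'$, of length $n'$.

Let $\mathcal S$ consist of $I$ and the sites whose enlarged blocks meet the region changed by Lemma 2. Sites of $O\setminus\mathcal S$ are still unvisited, and sites of $(\Sigma\cap E)\setminus\mathcal S$ are still visited. Hence

$$|\mathcal S|\le Cq,\qquad T(\gamma',\mathcal S)\ge(1-\epsilon)\tau-Cq. \tag{7.7}$$

For the inner walk, take the restriction of $\gamma$ to each $B(K)$. All its components meet $\Gamma_K$. Translate these pieces, with their sets $\Gamma_K$, into a row of disjoint boxes. By (7.6), the translated sets $\Gamma_K$ can be linked into one connected set of at most $Cq$ vertices. Only the two original endpoints can give ends outside it. Lemma 2 gives a walk $\gamma''$, of length $n''$.

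By (2.1) and (7.6),

$$|n'+n''-n|\le Cq,\qquad n-n''\le Cm+Cq,\qquad b(\gamma')+b(\gamma'')\le b(\gamma)+Cq. \tag{7.8}$$

*Step 5: summation.* We can recover $\gamma$ from the translation classes of $\gamma'$ and $\gamma''$, given the cubes, all translations, the connected sets used, and the original contents of the changed regions. These data consist of at most $C_\epsilon\log n$ positions and radii, each with polynomially many values, and of rooted connected sets of total size at most $Cq$ with their contents. So, for fixed $\tau$, there are at most $\exp(Cq+C_\epsilon\log^2n)$ possibilities.

By (5.1) and (7.7), the possible walks $\gamma'$ with a given length and starting vertex have total weight at most

$$\exp\big(fn'+Cr+Cq-(1-\epsilon)\tau\big).$$

The possible walks $\gamma''$ have total weight at most $Z_{n''}$. By (6.3), (7.5) and (7.8),

$$Z_{n''}e^{fn'}\le Z_n\exp\big(C\epsilon^{1/d}\tau+Cq+C\log n\big).$$

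Sum over $n'$ and $n''$. The probability of the walks under consideration, with a given value of $\tau$, is at most

$$\exp\big(-(1-\epsilon)\tau+C\epsilon^{1/d}\tau+Cr+C_\epsilon\log^2n\big).$$

We have $\log^2n\le Cr$ and $r\le\tau/A$. So this is at most $e^{-\tau/2}$ if $\epsilon$ is small and $A$ is large. Summing over $\tau\ge ct/2$, as in (7.3), proves Theorem 2. $\Box$

## References

Berestycki, N., and Yadin, A. (2019). Condensation of a self-attracting random walk. *Ann. Inst. H. Poincaré Probab. Statist.* **55** 835–861.

Bollobás, B., and Leader, I. (1991). Edge-isoperimetric inequalities in the grid. *Combinatorica* **11** 299–314.

Carmona, P., Nguyen, G. B., and Pétrélis, N. (2016). Interacting partially directed self avoiding walk. From phase transition to the geometry of the collapsed phase. *Ann. Probab.* **44** 3234–3290.

Chung, F., Graham, R., Frankl, P., and Shearer, J. (1986). Some intersection theorems for ordered sets and graphs. *J. Combin. Theory Ser. A* **43** 23–37.

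de Gennes, P.-G. (1979). *Scaling Concepts in Polymer Physics.* Cornell University Press.

den Hollander, F. (2009). *Random Polymers.* Lecture Notes in Math. **1974**. Springer.

Hammond, A., and Helmuth, T. (2019). Self-attracting self-avoiding walk. *Probab. Theory Related Fields* **175** 677–719.

Legrand, A., and Pétrélis, N. (2021). A sharp asymptotics of the partition function for the collapsed interacting partially directed self-avoiding walk. arXiv:2104.01247.

Madras, N., and Slade, G. (1993). *The Self-Avoiding Walk.* Birkhäuser.

Maggi, F. (2012). *Sets of Finite Perimeter and Geometric Variational Problems.* Cambridge University Press.

Matheron, G. (1968). Modèle séquentiel de partition aléatoire. Technical report, Centre de Morphologie Mathématique, Fontainebleau.

Orr, W. J. C. (1947). Statistical treatment of polymer solutions at infinite dilution. *Trans. Faraday Soc.* **43** 12–27.

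Owczarek, A. L., Prellberg, T., and Brak, R. (1993). New scaling form for the collapsed polymer phase. *Phys. Rev. Lett.* **70** 951–953.

Pétrélis, N., and Torri, N. (2018). Collapse transition of the interacting prudent walk. *Ann. Inst. H. Poincaré D* **5** 387–435.

Tesi, M. C., Janse van Rensburg, E. J., Orlandini, E., and Whittington, S. G. (1996). Interacting self-avoiding walks and polygons in three dimensions. *J. Phys. A* **29** 2451–2463.

Timár, Á. (2013). Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* **141** 475–480.

Zhang, Y. (2007). Limit theorems for maximum flows on a lattice. Preprint; published in *Probab. Theory Related Fields* **171** (2018) 149–202.
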